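\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools,hyperref}
\usepackage{fullpage}

\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}
\def\A{\mathbb{A}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[thm]{Remark}
\newtheorem{Exa}[thm]{Example}

\begin{document}

\title{Sharp Lang--Weil bounds for hypersurfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Weil's bound for plane curves holds, with no secondary error term, for geometrically irreducible hypersurfaces of degree $d\geq 3$ in any dimension, provided that $q\geq 16d^2$ or that $q$ exceeds an absolute constant. The only exceptions are projective Hermitian hypersurfaces. For $d\geq 4$ the lower bound holds over every finite field, which proves a conjecture of Slavov.
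\end{abstract}

\section{Introduction}

Fix a finite field $\F_q$ and integers $n\geq 2$ and $d\geq 3$. Put
\[\delta=(d-1)(d-2),\qquad \pi_m=|\P^m(\F_q)|.\]
A geometrically irreducible hypersurface of degree $d$ is one defined by an absolutely irreducible polynomial of degree $d$. For such an $X\subset\A^n_{\F_q}$, the theorem of Lang and Weil \cite{LW} gives
\[\bigl||X(\F_q)|-q^{n-1}\bigr|\leq \delta q^{n-3/2}+Cq^{n-2}\]
with $C=C(n,d)$. The following is known about the last term.

\begin{description}
\item[a)] For $n=2$, Aubry and Perret \cite{AP} show that
$q-\delta\sqrt q-d+1\leq |X(\F_q)|\leq q+\delta\sqrt q+1$.
\item[b)] Ghorpade and Lachaud \cite{GL} obtain $C=12(d+3)^{n+1}$. Wan and Zhang \cite{WZ} improve the underlying Betti number bounds, which remain exponential in $n$.
\item[c)] Cafure and Matera \cite{CM} obtain $C=5d^{13/3}$, and $C=5d^2+d+1$ for $q>15d^{13/3}$. Gemmell and Trudgian \cite{GT} refine the constants in this method.
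\item[d)] The sharpest bounds for large $q$ are due to Slavov \cite{Sl}. Up to $O_d(q^{n-5/2})$, he obtains $C=1+\pi^2/6$ in the upper bound and $C=d$ in the lower bound. For $q>15d^{13/3}$ he obtains $C=5$ and $C=d+0.6$, respectively.
\end{description}

We find the optimal constants and remove the $O_d$-term. Our bounds do not require $q$ to be large in terms of $d$.

\begin{thm}\label{thm:affine}
There is an effectively computable absolute constant $q_0$ with the following property. If $q\geq\min(16d^2,q_0)$, then every geometrically irreducible hypersurface $X\subset\A^n_{\F_q}$ of degree $d\geq3$ satisfies
\begin{equation}\label{eq:affine}
q^{n-1}-\delta q^{n-3/2}-(d-1)q^{n-2}\leq |X(\F_q)|\leq q^{n-1}+\delta q^{n-3/2}+q^{n-2}.
\end{equation}
\end{thm}

When $q$ is a square, a projective hypersurface is \emph{Hermitian of rank $r$} if it has an equation $\sum c_{ij}x_ix_j^{\sqrt q}=0$, where $c_{ji}=c_{ij}^{\sqrt q}$ and the matrix $(c_{ij})$ has rank $r$.

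\begin{thm}\label{thm:proj}
Suppose that $q\geq\min(16d^2,q_0)$. Let $X\subset\P^n_{\F_q}$ be a geometrically irreducible hypersurface of degree $d\geq3$. Then
\begin{equation}\label{eq:proj}
\pi_{n-1}-\delta q^{n-3/2}\leq|X(\F_q)|\leq\pi_{n-1}+\delta q^{n-3/2},
\end{equation}
unless $X$ is Hermitian of rank at least $4$, in which case the upper bound fails.
\end{thm}

\begin{Exa}[All four bounds are attained]
Let $d-1$ be a prime power and $q=(d-1)^{2j}$. The Fermat curve $C\subset\P^2$ of degree $d$ has $N=q+1-(-1)^j\delta\sqrt q$ rational points, so cones over $C$ attain both bounds in \eqref{eq:proj}. For $j$ even, removing a line that meets $C$ in $d$ rational points and taking a cylinder gives the lower bound in \eqref{eq:affine}. These examples are in \cite{Sl}. Now let $j$ be odd and large, and write $N_L=|(C\cap L)(\F_q)|$ for a rational line $L$. Then
\[\sum_L(N_L-1)(d-N_L)=d\bigl(N(q+1)-\pi_2\bigr)-N(N-1)<0,\]
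so $N_L=0$ for some $L$. The cylinder over $C\setminus L$ attains the upper bound in \eqref{eq:affine}.
\end{Exa}

For $d\geq4$, the lower bounds need no hypothesis on the field.

\begin{thm}\label{thm:lower}
If $d\geq4$, the lower bounds in \eqref{eq:affine} and \eqref{eq:proj} hold for every $q$.
\end{thm}

The left side of \eqref{eq:affine} is positive for $q\geq\delta^2+2d-2$, which gives the following.

\begin{Cor}
A geometrically irreducible hypersurface $X\subset\A^n_{\F_q}$ of degree $d\geq4$ has an $\F_q$-point if $q\geq\delta^2+2d-2$, and in particular if $q\geq(d-1)^4$.
\end{Cor}

This proves the conjecture in \cite{Sl} that $q>d^4+o(d^4)$ suffices. The argument of \cite{CM} needs $q>1.5d^4+o(d^4)$.

\begin{Rem}
The upper bound in \eqref{eq:proj} does need some hypothesis: the Fermat cubic surface over $\F_7$ has $99>\pi_2+2\cdot7^{3/2}$ points. Theorems \ref{thm:affine} and \ref{thm:proj} omit finitely many pairs $(d,q)$, and we do not determine the exceptions among them. The value of $q_0$ given by our proof is very large. For $d\geq10$, however, it is needed only in the range $2d-11/4<\sqrt q<4d$.
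\end{Rem}

Like \cite{CM} and \cite{Sl}, we slice $X$ by linear subspaces. We find a single geometrically irreducible plane section and sum over the $3$-spaces that contain it. This reduces the problem to surfaces in $\P^3$ that are not cones, for which we must beat \eqref{eq:proj} by a small margin. A surface that is far from normal has plane sections of small genus, and this gives the margin. For the other surfaces we bound the dimension of the Albanese variety and apply Deligne's theorem. When $\sqrt q$ is below roughly $2d$, we use the method of St\"ohr and Voloch \cite{SV} instead.

Throughout, $s=\sqrt q$, and for a hypersurface $X\subset\P^n_{\F_q}$ we write
\[\Delta(X)=\frac{|X(\F_q)|-\pi_{n-1}}{q^{n-2}}.\]
Thus \eqref{eq:proj} says that $|\Delta(X)|\leq\delta s$.

\section{Reducible members of a pencil}

We begin with a form of the bound of \cite{AP} for curves.

\begin{Lem}\label{lem:curve}
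Let $C\subset\P^2_{\F_q}$ be a reduced curve of degree $d$ with $k$ geometric components. Let $\tilde C$ be its normalization and $\sigma=\chi(\cO_{\tilde C})-\chi(\cO_C)$. Then
\[|\Delta(C)|\leq\delta s-\sigma(2s-1)+(k-1)(s+1)^2.\]
\end{Lem}

\begin{proof}
The sum $g$ of the genera of the components satisfies $2g=\delta-2\sigma+2(k-1)$. By Weil's theorem, $|\tilde C(\F_q)|$ differs from $q+1$ by at most $(k-1)(q+1)+2gs$. It differs from $|C(\F_q)|$ by at most $\sigma$.
\end{proof}

Call a line \emph{transversal} to a hypersurface of degree $d$ if it meets it in exactly $d$ geometric points. The next result is an analogue, in any characteristic, of Ruppert's bound \cite{Ru} for the number of reducible curves in a plane pencil.

\begin{Prop}\label{prop:pencil}
Let $X\subset\P^n$, $n\geq3$, be an integral hypersurface of degree $d$ over an algebraically closed field. Let $\Lambda$ be a linear subspace of codimension $2$ containing a transversal line. For a hyperplane $\Pi\supset\Lambda$, let $k_\Pi$ be the number of components of the reduced scheme $X\cap\Pi$. Then
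\[\sum_{\Pi\supset\Lambda}(k_\Pi-1)\leq d(d-1).\]
\end{Prop}

\begin{proof}
It suffices to sum over a finite set of hyperplanes. After cutting with a general $\P^3$, we may assume that $n=3$ and that $\Lambda$ is a transversal line. We use Mumford's intersection pairing \cite{Mu1} on the normalization of $X$. It satisfies the Hodge index theorem and is nonnegative on distinct prime divisors.

Let $A_1,\dots,A_k$ be the components of $X\cap\Pi$, of degrees $e_1,\dots,e_k$. Since $X\cap\Pi$ is reduced, none of them lies in the singular locus of $X$. For $i\neq j$, a general cone over $A_i$ cuts out $A_i+A'$, with $A'$ effective and not containing $A_j$. Hence $A_iA_j\leq e_ie_j$.

Let $V_\Pi$ be the space of real divisors $u=\sum x_iA_i$ with $\sum e_ix_i=0$. Let $\bar u\in\R^d$ be the function on $X\cap\Lambda$ that equals $x_i$ on $A_i\cap\Lambda$. Then
\[u^2=\sum_ie_ix_i^2-\sum_{i<j}(x_i-x_j)^2A_iA_j
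\geq|\bar u|^2-\sum_{i<j}(x_i-x_j)^2e_ie_j=(1-d)|\bar u|^2.\]
Two different members of the pencil meet only at the $d$ points of $X\cap\Lambda$. These are smooth on $X$, and the intersection is transversal. So $u\cdot u'=\langle\bar u,\bar u'\rangle$ for $u\in V_\Pi$ and $u'\in V_{\Pi'}$ with $\Pi\ne\Pi'$. For any $u_\Pi\in V_\Pi$, the Hodge index theorem now gives
\[0\geq\Bigl(\sum u_\Pi\Bigr)^2\geq\Bigl|\sum\bar u_\Pi\Bigr|^2-d\sum|\bar u_\Pi|^2.\]
Give $V_\Pi$ the norm $|\bar u|$. The summation map from the orthogonal sum $\bigoplus V_\Pi$ to $\R^d$ then has operator norm at most $\sqrt d$ and rank at most $d-1$. The square of its Hilbert--Schmidt norm, which is $\sum\dim V_\Pi=\sum(k_\Pi-1)$, is therefore at most $d(d-1)$.
\end{proof}

\begin{Cor}\label{cor:bertini}
Let $X\subset\P^n_{\F_q}$ be a geometrically irreducible hypersurface of degree $d$, with $q>d(d-1)$. Then there are a transversal $\F_q$-line $L\not\subset\{x_0=0\}$ and an $\F_q$-plane $\Pi\supset L$ such that $X\cap\Pi$ is geometrically integral.
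\end{Cor}

\begin{proof}
Let $f$ define $X$. The discriminant of the binary form $f(xu+yv)$, with $u_0=1$, is a nonzero polynomial in the coordinates of $u$ and $v$. Its degree in each of them is at most $d(d-1)<q$, so it is nonzero at some rational point. This gives $L$. If $n\geq3$, choose a rational $\Lambda\supset L$ of codimension $2$. By Proposition \ref{prop:pencil}, one of the $q+1$ rational hyperplanes through $\Lambda$ gives a geometrically integral section. Now induct on $n$.
\end{proof}

\section{The Albanese variety of a surface}

Let $S\subset\P^3$ be an integral surface of degree $d\geq3$ over an algebraically closed field of characteristic $p$. Let $\nu\colon S'\to S$ be its normalization, $Y$ the minimal resolution of $S'$, and $\phi\colon Y\to S$ the composite. Write $H$ and $K$ for the plane class and the canonical class of $Y$. Put $a=\dim\Alb Y$.

The sheaf $\nu_*\cO_{S'}/\cO_S$ has support of dimension at most $1$. Let $\tau\geq0$ be the coefficient of the linear term of its Hilbert polynomial. For every plane $\Pi$ we have
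\begin{equation}\label{eq:tau}
\chi(\cO_{\nu^*\Pi})-\chi(\cO_{S\cap\Pi})=\tau.
\end{equation}
By adjunction and the minimality of $Y$, the class $(d-4)H-K$ is effective. In particular, $\kappa\coloneqq KH\leq d(d-4)$.

\begin{Prop}\label{prop:alb}
Suppose that $S$ is not a cone and that $\tau\leq d-3$. Then:
\begin{enumerate}
\item[(a)] $2a\leq\frac34(d-2)^2$;
\item[(b)] $2a\leq\delta/2-d/4+1$ if $d\geq d_0$, where $d_0$ is an effective absolute constant.
\end{enumerate}
\end{Prop}

Over $\mathbb C$, a bound close to (b) follows from a theorem of Xiao \cite{Xi}, which rests on Hodge theory. We use intersection theory on the product of $Y$ with a curve, in the manner of Weil's proof of the Riemann hypothesis for curves and of Mumford's gap principle \cite{Mu2}.

We may enlarge the ground field so that it is uncountable. We will use two facts about integral curves $C\subset Y$.

First, if $C^2>0$, then the Jacobian of the normalization of $C$ surjects onto $\Alb Y$, so $a$ is at most the geometric genus $g(C)$. Otherwise a nonconstant map from $Y$ to an abelian variety would contract $C$, contrary to the Hodge index theorem.

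Second, if $C$ passes through a very general point $P$, then $C^2\geq0$, and $C^2>0$ if $C$ is singular at $P$. Indeed, integral curves form countably many families. In a family with $C^2\leq0$, distinct members are disjoint. Such a family has dimension at most $1$ (and $0$ if $C^2<0$), so the singular points of its members lie on a curve.

The surface $S$ is \emph{strange} if its tangent planes at smooth points have a common point.

\begin{Lem}\label{lem:strange}
If $S$ is strange and not a cone, then $a\leq(d-2)^2/4$.
\end{Lem}

\begin{proof}
Let the common point be $O=(0:0:0:1)$. The equation of $S$ is then a polynomial in $x_0,x_1,x_2,x_3^p$. Since $S$ is not a cone, the projection $Y\dashrightarrow\P^2$ from $O$ is dominant. By Bertini's theorem, the reduced preimage of a general line is an integral curve $C$, and $C^2>0$. This curve is birational to a component of a plane curve $f(u,v^p)=0$, where each monomial $u^iw^j$ of $f(u,w)$ has $i+2j\leq d$. The purely inseparable map $(u,v)\mapsto(u,v^p)$ preserves the geometric genus. By Baker's bound, $g(C)$ is at most the number of pairs $i,j\geq1$ with $i+2j<d$, which is $\lfloor(d-2)^2/4\rfloor$.
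\end{proof}

This proves Proposition \ref{prop:alb} for strange surfaces. \emph{For the rest of the section, $S$ is not strange and $\tau\leq d-3$.}

\begin{Lem}\label{lem:tangent}
If $\Pi$ is the tangent plane at a very general point, then $\phi^*\Pi$ is integral.
\end{Lem}

\begin{proof}
As $S$ is not strange, $\Pi$ avoids any prescribed countable set of points. So it misses the images of the curves contracted by $\phi$. It also contains no curve of singular points of $S$, and no image of a curve of negative self-intersection.

If $\phi^*\Pi$ is not integral, write it as $A+B$ with $A$ integral of degree $e$, where $1\leq e\leq d/2$. Then $AB=e-A^2\leq e$. Let $A_0+B_0$ be the corresponding decomposition of the plane curve $S\cap\Pi$. The maps $A\to A_0$ and $B\to B_0$ are finite and generically isomorphisms. Hence $\chi(\cO_A)\geq\chi(\cO_{A_0})$ and $\chi(\cO_B)\geq\chi(\cO_{B_0})$. Now \eqref{eq:tau} gives $\tau\geq e(d-e)-AB\geq e(d-e-1)\geq d-2$, a contradiction.
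\end{proof}

Let $\iota\colon T\to Y$ be the normalization of a very general plane section, and let $\Gamma\subset Y\times T$ be its graph. Let $F$ be the class of a fiber of $Y\times T\to T$. Every divisor class on $Y\times T$ is numerically of the form
\[D+hF+\cQ,\]
where $D$ comes from $Y$, and $\cQ\in H^1(Y)\otimes H^1(T)$ is the class of a homomorphism $\psi$ from $\Alb Y$ to the Jacobian $J$ of $T$. By the K\"unneth formula, products of the forms $F\cQ$, $DD'\cQ$ and $\cQ\cQ'\cQ''$ vanish.

On $T\times T$, the classes of $\alpha,\alpha'\in\operatorname{End}(J)\otimes\Q$ have intersection number $-\Tr(\alpha\alpha'^\dagger)$, where $\dagger$ is the Rosati involution. The class $\cQ$ pulls back to that of $\psi j$, where $j\colon J\to\Alb Y$ is the natural surjection. Let $\epsilon=\epsilon^\dagger$ be the projector onto the complement of $\ker j$. It has trace $2a$, satisfies $j\epsilon=j$, and factors through $j$. So it comes from a rational class $\cP\in H^1(Y)\otimes H^1(T)$, and
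\[H\cP\cQ=-\Tr(\psi j)=\cQ\Gamma\quad\text{for all $\cQ$},\qquad H\cP^2=\cP\Gamma=-2a.\]

To an effective divisor $\cC\equiv D+hF+\cQ$ we attach the numbers
\[e=DH,\qquad h,\qquad \theta=-\cP^2D,\qquad r=-\cQ\Gamma,\qquad\mu=\mult_\Gamma\cC.\]
They are additive in $\cC$, and $\cC\Gamma=e+h-r$. Restricting to a general fiber shows that $e\geq\mu$. We have $h\geq0$ because $dh=H^2\cC$. Finally, $\theta\geq0$ by the Hodge index theorem on the product of $T$ with each component of that fiber.

\begin{Lem}\label{lem:hodge}
If $\cC$ is a prime divisor with $\mu\geq1$, then for every real $z$,
\[2z\mu\Bigl(2a-\frac re\Bigr)-z^2\theta\leq\cC\Gamma+\mu\kappa+\frac{\mu^2d}{e}\Bigl(2-\frac he\Bigr).\]
\end{Lem}

\begin{proof}
Blow up $\Gamma$, with exceptional divisor $E$. Then $E^3=\kappa$, and for classes $U,U'$ on $Y\times T$ we have $EUU'=0$ and $E^2U=-U\Gamma$. Put $y=\mu/e$ and $U=yH+z\cP$. On the strict transform of $\cC$, which has class $\cC-\mu E$, the class $F$ is numerically nonzero, $F^2=0$, and $(E-U)F=\mu-ye=0$. The Hodge index theorem on this surface gives
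\[0\geq(E-U)^2(\cC-\mu E)=-\cC\Gamma-\mu\kappa-2\mu\,U\Gamma+U^2\cC.\]
Substitute $U\Gamma=yd-2az$ and $U^2\cC=y^2dh-2yzr-z^2\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alb}(a)]
The tangent planes at the points $\iota(t)$ cut out a divisor $\cC\equiv H+hF$ with $\mu\geq2$. Here $h\leq d(d-1)$, since the Gauss map is given by forms of degree $d-1$. The divisor $\cC$ is prime by Lemma \ref{lem:tangent}. It has $e=d$, $r=0$ and $\theta=2a$, so Lemma \ref{lem:hodge} with $z=\mu$ gives
\begin{equation}\label{eq:tangent}
2a\leq2+\frac{d(d-4)}{\mu}+\frac{d+(d-1)\max(d-\mu^2,0)}{\mu^2}.
\end{equation}
For $d\geq4$ the right side is largest at $\mu=2$, where it equals $\frac34(d-2)^2$. For $d=3$ we have $\mu=2$, so $2a\leq5/4$ and $a=0$.
\end{proof}

For (b) we need lower bounds on $\cC\Gamma$. Let $\Omega=\iota^*\Omega^1_Y$ be the conormal bundle of $\Gamma$.

\begin{Lem}\label{lem:liouville}
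The bundle $\Omega$ is an extension of line bundles of degree at most $d^2$, and every effective $\cC$ satisfies $\cC\Gamma\geq-\mu d^2$. Moreover, for general $t\in T$ there is a tangent direction $P'$ at $P=\iota(t)$ such that
\[\cC\Gamma\geq-(\mu+\mu')d^2/2,\]
where $\mu'$ is the multiplicity of the fiber $\cC_t$ at the infinitely near point $P'$.
\end{Lem}

\begin{proof}
Suppose that an effective divisor $G$ on a smooth threefold has multiplicity $m$ along a smooth curve $R$, whose conormal bundle $N^\vee$ is an extension of line bundles of degree at most $b$. The leading term of the equation of $G$ is a nonzero section of $\Sym^mN^\vee\otimes\cO(G)|_R$. Hence
\begin{equation}\label{eq:leading}
GR\geq-mb.
\end{equation}

On a finite cover of $T$, we divide all degrees by the degree of the cover. The bundle $\Omega(2H)$ is generically generated by sections of $\Omega^1_{\P^3}(2)$. So on any cover, a quotient line bundle of $\Omega$ has degree at least $-2d$, and its kernel has degree at most $\kappa+2d\leq d^2$. The image of $\Omega\to\Omega^1_T$ is a quotient of degree at most $d^2$. With \eqref{eq:leading}, this proves the first sentence.

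On $\P(\Omega)$, the class $\cO(1)-(\kappa/2+1)F$ has negative square, so it is not nef. A curve on which it is negative gives a finite cover $T'\to T$ and a quotient line bundle of $\Omega|_{T'}$ of degree $\xi\leq\kappa/2+1\leq d^2/2$. Pull back to $Y\times T'$, which does not change $\mu$, and blow up the graph. The quotient defines a section $R$ of the exceptional divisor $E$, with $ER=-\xi$. The conormal bundle of $R$ is an extension of line bundles of degrees $\xi$ and $\kappa-2\xi$. Let $\mu'\leq\mu$ be the multiplicity along $R$ of the strict transform of $\cC$. By \eqref{eq:leading},
\[-\cC\Gamma\leq\mu\xi+\mu'\max(\xi,\kappa-2\xi)=(\mu-\mu')\xi+\mu'\max(2\xi,\kappa-\xi)\leq(\mu-\mu')\frac{d^2}2+\mu'd^2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alb}(b)]
Suppose that $d$ is large and $2a>\delta/2-d/4+1$. All implied constants below are absolute and effective.

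\emph{Step 1: an auxiliary divisor.} Consider $\cO((d-1)H)\boxtimes\mathcal L$, where $\mathcal L$ has degree $d^3$ on $T$. It has at least $\binom{d+2}{3}(d^3-d^2)\geq d^6/6$ independent sections. By Lemma \ref{lem:liouville}, vanishing to order at least $d^{5/4}$ along $\Gamma$ imposes at most
\[\sum_{0\le i<d^{5/4}}(i+1)(d^3+d^2+id^2+1)=O(d^{23/4})\]
linear conditions. So some nonzero section vanishes to this order. Its divisor has $\theta+e+h\leq2d^3$ and $\cC\Gamma\leq2d^3$, and therefore satisfies
\[d^{1/4}(\theta+e+h)+\cC\Gamma<3d^2\mu.\]
By additivity, one of its prime components satisfies the same inequality. Let $\cC$ be such a component. Since $\cC\Gamma\geq-\mu d^2$, we get
\[\mu\geq1,\qquad\theta+e+h\leq4d^{7/4}\mu,\qquad\cC\Gamma\leq3d^2\mu.\]

\emph{Step 2: a curve of high multiplicity.} The right side in Lemma \ref{lem:hodge} is at most $4d^2\mu$. Taking $z=d^{1/8}$ gives $2a-r/e\leq4d^{15/8}$. Hence
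\[-\cC\Gamma=r-e-h\geq(2a-8d^{15/8})e.\]
Lemma \ref{lem:liouville} now gives $\mu+\mu'\geq(1-\eta)e$, with $0<\eta=O(d^{-1/8})$. Take $t$ very general, so that $P=\iota(t)$ is a very general point of $Y$. Some integral component $C$ of $\cC_t$, of degree $c=CH\geq1$, has multiplicities $m\geq m'$ at $P$ and $P'$ with
\begin{equation}\label{eq:mult}
m+m'\geq(1-\eta)c.
\end{equation}
We show that no such curve exists.

\emph{Step 3: the case $c\leq2$.} A line through $P$ would lie in the tangent plane, contrary to Lemma \ref{lem:tangent}. If $c=2$, then $C$ is a smooth conic with $0\leq C^2\leq4/d$, so $C^2=0$. Thus $C$ is a fiber of a ruling of $Y$ over a curve of genus $a$, and $(K+H)C=0$. A component of a reducible fiber either has nonnegative $K$-degree or is a $(-1)$-curve, and a $(-1)$-curve has positive $H$-degree by minimality. So $K+H$ is nonnegative on all components of fibers, and hence zero on them. It is then numerically a multiple of $C$, so $(K+H)^2=0$. Therefore
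\[8(1-a)\geq K^2=-2\kappa-d\geq7d-2d^2.\]
This says that $2a\leq\delta/2-d/4+1$, contrary to our assumption.

\emph{Step 4: the case $c\geq3$.} By \eqref{eq:mult}, $m\geq0.49c$. So $C$ is singular at $P$, whence $C^2>0$ and $a\leq g(C)$. Adjunction and the Hodge index theorem give
\[m(m-1)\leq C^2+KC+2\leq c^2/d+(d-4)c+2,\]
which forces $c\leq5d$.

If $\phi(C)$ lies in a plane, that plane is tangent at $P$. By Lemma \ref{lem:tangent}, $C$ is the whole tangent section, so this section has multiplicity $m\geq0.49d\geq3$. Then \eqref{eq:tangent} gives $2a\leq\frac49d^2+O(d)$, a contradiction.

Otherwise, project from the line through $P$ in the direction $P'$. This gives a nonconstant function $u$ on $C$ of degree at most $c-m-m'\leq\eta c$. The function field of $C$ is a simple extension of the subfield generated by $u$. So it is generated by $u$ and a suitable ratio of linear forms, which has degree at most $c$. Riemann's inequality gives $a\leq g(C)\leq\eta c^2\leq25\eta d^2$, again a contradiction.
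\end{proof}

\section{Large fields}

For a surface over $\F_q$, the numbers $a$ and $\tau$ and the property of being a cone refer to $\overline\F_q$. Let $\beta=d^3-4d^2+6d-3$, the primitive second Betti number of a smooth surface of degree $d$.

\begin{Lem}\label{lem:two}
Let $S\subset\P^3_{\F_q}$ be a geometrically irreducible surface of degree $d$, with $q>d(d-1)$. Then
\begin{align}
|\Delta(S)|&\leq(1+1/q)\bigl(\delta s-\tau(2s-1)\bigr)+d(d-1)(1+1/s)^2+d-1,\label{eq:first}\\
|\Delta(S)|&\leq2as+\tau+\beta.\label{eq:second}
\end{align}
\end{Lem}

\begin{proof}
Let $L$ be a transversal $\F_q$-line. Summing over the $q+1$ rational planes through $L$ gives
\[\Delta(S)=1-|(S\cap L)(\F_q)|+\frac1q\sum_{\Pi\supset L}\Delta(S\cap\Pi).\]
Each $S\cap\Pi$ is reduced, and $\nu^*\Pi$ is a partial normalization of it. By \eqref{eq:tau}, Lemma \ref{lem:curve} applies with $\sigma\geq\tau$. Proposition \ref{prop:pencil} then gives \eqref{eq:first}.

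For \eqref{eq:second} we use $\ell$-adic cohomology over $\overline\F_q$ and Deligne's bounds on weights \cite{De}. The groups $H^0(S)$ and $H^4(S)$ and the plane class contribute $\pi_2$ to the trace formula. Since $\P^3\setminus S$ is smooth and affine, $H^1(S)=0$.

The quotient of $H^2(S)$ by the plane class is $H^3_c(\P^3\setminus S)$. We bound it by specialization, as in \cite{WZ}. Put $S$ in a pencil with smooth general member, and let $\rho\colon\mathcal U\to\A^1$ be the family of complements. As $\rho$ is affine and $\mathcal U$ is a smooth fourfold, $R\rho_!\Q_\ell[4]$ lies in perverse degrees $\geq0$ by Artin's theorem \cite[\S4.1]{BBD}. So $R^3\rho_!\Q_\ell$ has no sections with finite support, and its stalks have dimension at most its generic rank $\beta$. This part contributes at most $\beta q$.

The map $H^3(S')\to H^3(Y)$ is injective, because the exceptional curves have a nondegenerate intersection matrix. The kernel of $H^3(S)\to H^3(S')$ is a quotient of $H^2(S,\nu_*\Q_\ell/\Q_\ell)$, which has weights at most $2$. The stalk of $\nu_*\Q_\ell/\Q_\ell$ at a closed point has dimension at most that of the fiber of $\nu_*\cO_{S'}/\cO_S$. So its generic ranks along the curves in its support add up to at most $\tau$, and the kernel has dimension at most $\tau$. Since $\dim H^3(Y)=2a$, the group $H^3(S)$ contributes at most $2aq^{3/2}+\tau q$.
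\end{proof}

Let $d_1\geq\max(d_0,10)$ be a sufficiently large absolute constant. Say that $q$ is \emph{large for $d$} if one of the following holds:
\begin{enumerate}
\item[(i)] $s\geq4d$;
\item[(ii)] $d\geq d_1$ and $s\geq2d-11/4$;
\item[(iii)] $d=4$ and $q\geq37$, or $d\in\{5,6\}$ and $s\geq\delta-2$.
\end{enumerate}
In each case $s\geq2d-3$ and $q>d(d-1)$.

\begin{Lem}\label{lem:gap}
Let $q$ be large for $d$, and put $\gamma=(2\delta s+d+1)/q$. If the surface $S$ of Lemma \ref{lem:two} is not a cone, then $|\Delta(S)|\leq\delta s-\gamma$.
\end{Lem}

\begin{proof}
Note that $\gamma<d$. If $\tau\geq d-2$, then \eqref{eq:first} shows that $\delta s-|\Delta(S)|$ is at least
\[\gamma_1=(1+1/q)(d-2)(2s-1)-\delta/s-d(d-1)(1+1/s)^2-(d-1).\]
If $\tau\leq d-3$, then \eqref{eq:second} shows that it is at least
\[\gamma_2=(\delta-2a^*)s-(d-3)-\beta,\]
where $a^*$ is the largest integer allowed for $a$ by Proposition \ref{prop:alb}. Both $\gamma_1$ and $\gamma_2$ increase with $s$, while $\gamma$ decreases. So it suffices to check the smallest $s$ in each range.

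In (i), $\gamma_1\geq6.8d^2-17.05d+3>d$. Since $\delta-2a^*\geq(d^2-4)/4$, also $\gamma_2\geq4d^2-11d+6>d$.

In (ii), $\gamma_1\geq3d^2-O(d)$. Since $\delta-2a^*\geq d^2/2-5d/4$, also $\gamma_2\geq d^2/8-O(d)$. Both exceed $d$ once $d_1$ is large.

In (iii), we have $a^*\leq1,3,6$ for $d=4,5,6$, respectively. For $(d,q)=(4,37)$ we get $\gamma_1>2.6$, $\gamma_2>2.3$ and $\gamma<2.2$. For $(d,s)=(5,10)$ we get $\gamma_1>27$ and $\gamma_2\geq6$. For $(d,s)=(6,18)$ we get $\gamma_1>100$ and $\gamma_2\geq36$.
\end{proof}

\begin{Prop}\label{prop:large}
If $q$ is large for $d$ and $n\geq3$, then \eqref{eq:proj} and the upper bound in \eqref{eq:affine} hold for all geometrically irreducible hypersurfaces of degree $d$.
\end{Prop}

\begin{proof}
Let $X\subset\P^n$ be the hypersurface or its projective closure, with $\{x_0=0\}$ at infinity. Take $\Pi$ as in Corollary \ref{cor:bertini}. For a rational linear subspace $M\supseteq\Pi$ of dimension $m$, put
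\[\Delta_M=\Delta(X\cap M),\qquad
\Delta^\circ_M=\frac{|(X\cap M\cap\A^n)(\F_q)|-q^{m-1}}{q^{m-2}}.\]
Each rational point outside $\Pi$ lies in exactly one of the $\pi_{n-3}$ rational $3$-spaces $M\supset\Pi$. If $w$ denotes any of $\Delta$, $-\Delta$, $\Delta^\circ$, this gives
\[q^{n-3}(w_{\P^n}-w_\Pi)=\sum_{\dim M=3}(w_M-w_\Pi).\]
Since $\pi_{n-3}(1-1/q)\leq q^{n-3}$, we conclude that $w_{\P^n}\leq b$ provided that
\begin{equation}\label{eq:criterion}
b-w_M\geq(b-w_\Pi)/q\geq0\quad\text{for every $3$-space $M\supset\Pi$.}
\end{equation}
Each surface $X\cap M$ is geometrically integral, because $X\cap\Pi$ is. If it is a cone, its vertex is unique, hence rational, and lies outside $\Pi$.

Take $w=\pm\Delta$ and $b=\delta s$. Then $0\leq b-w_\Pi\leq2\delta s$ by Lemma \ref{lem:curve}. If $X\cap M$ is a cone, then $w_M=w_\Pi$. Otherwise $b-w_M\geq\gamma$ by Lemma \ref{lem:gap}. So \eqref{eq:criterion} holds, and \eqref{eq:proj} follows.

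Now take $w=\Delta^\circ$ and $b=\delta s+1$. With $Z=\delta s-\Delta_\Pi\in[0,2\delta s]$, we have $0\leq b-w_\Pi\leq Z+d$. If $X\cap M$ is not a cone, then $w_M\leq\Delta_M+1+1/q$, so $b-w_M\geq(2\delta s+d)/q$. If it is a cone with vertex at infinity, then $w_M=w_\Pi$. If it is a cone with vertex in $\A^n$, then $w_M=(1-1/q)\Delta_\Pi$, so $b-w_M\geq1+(1-1/q)Z$. In all three cases \eqref{eq:criterion} holds.
\end{proof}

\section{Small fields}

We use three known results.
\begin{itemize}
\item A hypersurface of degree $d$ in $\P^m_{\F_q}$ has at most $dq^{m-1}+\pi_{m-2}$ rational points (Serre \cite{Se}).
\item A hypersurface $X\subset\P^n_{\F_q}$, $n\geq3$, of degree $d$ with no $\F_q$-linear component satisfies $\Delta(X)\leq(d-2)q+d-1$ (Homma and Kim \cite{HK}).
\item Let $C$ be a geometrically irreducible plane curve of degree $e\geq2$ that is \emph{Frobenius nonclassical}, meaning that the Frobenius image of a general point lies on the tangent line at that point. Then $e\geq s+1$, with equality only if $C$ is Hermitian. Moreover, $|C(\F_q)|\geq e(q-e+2)$, with equality if $C$ is smooth (Borges and Homma \cite[Corollaries 1.4 and 3.2]{BH}, extending Hefez and Voloch \cite{HV}).
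\end{itemize}

\begin{Lem}\label{lem:mult}
An effective cycle $Z$ of dimension $m$ in $\P^n_{\overline\F_q}$ satisfies
$\sum_{x\in\P^n(\F_q)}\mult_xZ\leq\pi_m\deg Z$.
\end{Lem}

\begin{proof}
We may assume that $Z$ is integral and $m\geq1$. A proper intersection with a hyperplane through $x$ does not lower the multiplicity at $x$. In $\A^n$, cutting by the $q$ rational level sets of a coordinate that is nonconstant on $Z$ gives the bound $q^m\deg Z$ by induction. In $\P^n$, choose a coordinate hyperplane not containing $Z$. Use the affine bound outside it and induction on it.
\end{proof}

The next proof follows St\"ohr and Voloch \cite{SV} in the Frobenius classical case. In the nonclassical case it passes to plane sections, as Asgarli, Duan and Lai \cite{ADL} do.

\begin{Prop}\label{prop:small}
Let $X\subset\P^n_{\F_q}$, $n\geq3$, be a geometrically irreducible hypersurface of degree $d\geq10$, and let $s\leq2d-11/4$. Then either $X$ is Hermitian or
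\begin{equation}\label{eq:strong}
|X(\F_q)|\leq q^{n-1}+\delta q^{n-3/2}+q^{n-2}.
\end{equation}
\end{Prop}

\begin{proof}
The bound \eqref{eq:strong} holds whenever $\Delta(X)\leq\delta s-1/(q-1)$. Note also that
\begin{equation}\label{eq:identity}
\delta s-(d-2)q=(d-2)s(d-1-s).
\end{equation}
If $2\leq q\leq(d-1)^2-3$, then $s(d-1-s)\geq1.4$, by concavity and a check at the endpoints. So \eqref{eq:identity} is at least $d$, and the Homma--Kim bound gives $\Delta(X)\leq\delta s-1$. Assume from now on that $q\geq(d-1)^2-2$.

Let $f$ define $X$, write $f_i=\partial f/\partial x_i$, and put $G=\sum x_i^qf_i$. Suppose that $f\nmid G$. On the chart $x_0=1$, Euler's formula gives
\[G\equiv f+\sum_{i\geq1}(x_i^q-x_i)f_i\pmod f.\]
The right side vanishes to order at least $2$ at each rational point of $X$, and the same holds on the other charts. Applying Lemma \ref{lem:mult} to the cycle $f=G=0$ gives
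\begin{equation}\label{eq:SV}
2|X(\F_q)|\leq d(d+q-1)\pi_{n-2}.
\end{equation}
If all rational points of $X$ are singular, we obtain \eqref{eq:SV} by using a nonzero $f_i$ in place of $G$. Since $\pi_{n-2}<q^{n-1}/(q-1)$, the bound \eqref{eq:SV} implies \eqref{eq:strong} when
\[(d-2)s(2d-2-s)\geq d^2-2+\frac{d^2}{q-1}.\]
This holds: the right side is at most $d^2$, and the left side is at least $\frac34(d-2)(2d-\frac{11}4)\geq d^2$.

It remains to treat the case where $f\mid G$ and $X$ has a smooth rational point $P$. As $d\leq q$, the tangent hyperplane $T_P$ contains a rational point $Q\notin X$. Let $\Pi$ be any of the $q^{n-2}$ rational planes that contain the line $PQ$ and do not lie in $T_P$. Then $X\cap\Pi$ is smooth at $P$, with tangent line $PQ$. Its geometric component $C$ through $P$ is therefore defined over $\F_q$, has multiplicity one, and is not a line. Since $f\mid G$, it is Frobenius nonclassical, so $\deg C\geq s+1>d-1$. Hence $C=X\cap\Pi$ and $q\leq(d-1)^2$. As $(d-1)^2-1=d(d-2)$ is not a prime power, two cases remain.

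\emph{The case $q=(d-1)^2-2$.} Here \eqref{eq:identity} lies between $d-5/2$ and $d-2$. By \cite{BH},
\[\Delta(C)\geq(d-2)q-2>\delta s-d>\delta s-(2s-1).\]
So $C$ is smooth by Lemma \ref{lem:curve}, and $\Delta(C)=(d-2)q-2$. The planes $\Pi$ cover the rational points outside $T_P$, and each contains $P$. With Serre's bound for $X\cap T_P$, this gives
\[\Delta(X)\leq(d-2)q-2+(d-1)\leq\delta s-1/2.\]

\emph{The case $q=(d-1)^2$.} Here every $f|_\Pi$ is a scalar multiple of a Hermitian form. Scale $f$ so that it equals $1$ on a rational vector representing $Q$. Then $f$ takes values in $\F_s$ on the rational vectors of every $\Pi$. Choose coordinates with $T_P=\{x_0=0\}$, and write
\[f(1,y)=\sum c_{u,v}\,y^{u+sv},\]
where $u,v$ are multi-indices with entries in $\{0,\dots,s-1\}$. As a function on $\F_q^n$, this equals its $s$-th power $\sum c_{u,v}^s\,y^{su+v}$. All exponents are less than $q$, so $c_{v,u}=c_{u,v}^s$. If $c_{u,v}\neq0$, then both $|u|+s|v|$ and $s|u|+|v|$ are at most $d=s+1$. This forces $|u|,|v|\leq1$, so $X$ is Hermitian.
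\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:affine}, \ref{thm:proj} and \ref{thm:lower}]
The case $n=2$ is in \cite{AP}, so let $n\geq3$. By Serre's bound, the closure of an affine hypersurface has at most $dq^{n-2}+\pi_{n-3}$ rational points at infinity. So the lower bound in \eqref{eq:proj} implies the lower bound in \eqref{eq:affine}.

Let $d\geq4$. If $q$ is large for $d$, Theorem \ref{thm:lower} follows from Proposition \ref{prop:large}. Otherwise, since $\delta-2\geq4d$ for $d\geq7$, either $s<\delta-2$, or $d=4$ and $q\leq32$. In both cases $s+s/(q-1)\leq\delta$. Then $\pi_{n-1}<q^n/(q-1)\leq\delta q^{n-3/2}$, and the lower bound in \eqref{eq:proj} is negative. This proves Theorem \ref{thm:lower}.

Put $q_0=16d_1^2$ and let $q\geq\min(16d^2,q_0)$. If $q$ is large for $d$, Proposition \ref{prop:large} gives \eqref{eq:affine} and \eqref{eq:proj}. Otherwise $q_0\leq q<16d^2$, so $d>d_1$ and hence $s<2d-11/4$. The lower bounds hold by Theorem \ref{thm:lower}. Let $X$ denote the projective hypersurface, or the closure of the affine one. By Proposition \ref{prop:small}, both upper bounds hold unless $X$ is Hermitian.

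Suppose finally that $X$ is Hermitian of rank $r$, so that $\delta s=(s-1)q$. The point count of Bose and Chakravarti \cite{BC}, valid for every rank $r\geq1$, reads
\[\Delta(X)=\frac{s^4+(-1)^rs^{5-r}}{s+1}.\]
This is $0$ for $r=1$, equals $\delta s$ for $r=3$, and exceeds $\delta s$ for all other $r$. For $r\geq4$ it is at most $\delta s+s$. Geometric irreducibility means that $r\geq3$, so Theorem \ref{thm:proj} follows.

The section $X_\infty$ at infinity is Hermitian of rank at least $r-2$, and the affine part of $X$ has
\[q^{n-1}+\bigl(\Delta(X)-\Delta(X_\infty)/q\bigr)q^{n-2}\]
rational points. The bracket is at most $\delta s$ if $r=3$, and at most $\delta s+s-(s-1)=\delta s+1$ if $r\geq4$. This completes the proof of Theorem \ref{thm:affine}.
\end{proof}

\end{document}
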